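\documentclass[a4paper]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=false,linktocpage=true]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PSp}{PSp}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\g}{\mathfrak g}
\newcommand{\gc}{\mathfrak g_{\mathbb C}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fu}{\mathfrak u}
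\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Lv}{\mathcal L}
\newcommand{\Pp}{\mathcal P^+}
\newcommand{\Up}{\mathcal U^+}
\newcommand{\Upp}{\mathcal U^+_{>0}}
\newcommand{\Unn}{\mathcal U^+_{\geq 0}}
\newcommand{\defin}{\emph}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title[Positive representations without punctures or framings]{Parametrizing spaces of positive representations without punctures or framings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
O.\;Guichard, E.\;Rogozinnikov and A.\;Wienhard parametrized the spaces of positive framed representations of punctured surface groups. We remove both the punctures and the framing. For a closed surface, we prove that the positive representations are exactly those in the Cayley components, as conjectured by S.\;Bradlow, B.\;Collier, O.\;Garc\'ia-Prada, P.\;Gothen and A.\;Oliveira. This parametrizes the space of positive representations, and we complete the count of its connected components. For a punctured surface, we show that the non-framed space is homeomorphic to a closed half of the framed one, and so has the same homotopy type. The method also determines all components of the character variety of a closed surface group in a simple adjoint group which is not Hermitian.
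\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\Theta$-positive structures of O.\;Guichard and A.\;Wienhard~\cite{GW} exist on four families of simple Lie groups: split groups, Hermitian groups of tube type, indefinite orthogonal groups, and the exceptional groups $F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$. Each structure singles out a space $\Rep_+$ of positive representations of a surface group. For closed surfaces these spaces are higher rank Teichm\"uller spaces, i.e.\ unions of components of the character variety made of discrete and faithful representations~\cite{GLW,BGLPW}.

For a surface $S$ with punctures, O.\;Guichard, E.\;Rogozinnikov and A.\;Wienhard~\cite{GRW} extended the coordinates of~\cite{FG,AGRW} to all four families. They proved that the space of positive \emph{framed} representations is
\begin{equation}\label{eq:GRW}
\Rep_+^{\fr}(\pi_1(S),G)\cong\bigl((\Upp)^{-2\chi(S)}\times\Lv_0^{1-\chi(S)}\bigr)/\Lv_0,
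\end{equation}
where $\Upp$ is the positive semigroup and $\Lv_0$ is its stabilizer in the Levi subgroup. This space has the homotopy type of $K_0^{1-\chi(S)}/K_0$, where $K_0$ is a maximal compact subgroup of $\Lv_0$. For the non-framed space they obtained the number of connected components. Closed surfaces have no ideal triangulations and are not covered.

For a closed surface $\Sigma$ of genus $g\geq2$, S.\;Bradlow, B.\;Collier, O.\;Garc\'ia-Prada, P.\;Gothen and A.\;Oliveira~\cite{BCGGO} used Higgs bundles to parametrize certain components of the character variety, the \defin{Cayley components}. They conjectured that these are exactly the positive components; the same expectation is stated in~\cite{GLW}. This is known for Lusztig's positivity~\cite{H92,FG}, for Hermitian groups~\cite{BIW,BGR} and for $\SO(p,q)$~\cite{ABCGGO,BP}. For the exceptional family it was not known whether other positive components exist.

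In this article we prove this conjecture, and we determine the non-framed space for punctured surfaces. The precise statements follow.

In the first three theorems $G$ is a \defin{simple adjoint group}, by which we mean the noncompact group of real points of an absolutely simple algebraic group of adjoint type. Its Lie algebra is $\g$. We fix a complex structure on $\Sigma$, with canonical bundle $\K$.

\begin{teo}\label{thm:cayley}
If $G$ has a $\Theta$-positive structure, then $\Rep_+(\pi_1(\Sigma),G)$ is the union of the Cayley components associated with $\Theta$. In particular, it is homeomorphic to
$$\M_{\K^{m+1}}(\tilde G)\times\bigoplus_{i=1}^{\#\Theta}H^0(\Sigma,\K^{l_i+1}).$$
\end{teo}

The first factor is the moduli space of $\K^{m+1}$-twisted Higgs bundles for a real group $\tilde G$ with maximal compact subgroup $K_0$ (see Fact~\ref{fact:cayley}). Positivity only depends on the adjoint representation, so the theorem also characterizes positive representations into locally isomorphic groups.

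As for punctured surfaces, the components are governed by $K_0$:

\begin{teo}\label{thm:count}
Assume moreover that $\g$ is not $\so(p,p+1)$ with $p\geq2$. The connected components of $\Rep_+(\pi_1(\Sigma),G)$ correspond bijectively to those of $\Hom(\pi_1(\Sigma),K_0)/K_0$, except that the Hitchin component has to be added if $G$ is split and $\Theta$ is not the set of all simple roots.
\end{teo}

The excluded groups have further components, which were counted in~\cite{Col,AC,ABCGGO}. The proof also describes the rest of the character variety, whether or not $G$ has a positive structure:

\begin{teo}\label{thm:all}
Assume that $G$ is not Hermitian. Every connected component of $\Rep(\pi_1(\Sigma),G)$ either consists of positive representations or contains a representation into a compact subgroup. There is exactly one component of the second kind for each topological $G$-bundle over $\Sigma$. In particular, a component consists of discrete and faithful representations if and only if it is positive for some $\Theta$.
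\end{teo}

For these groups, this proves the remaining conjectures in the introduction of~\cite{BCGGO}, where all exceptional real forms are listed as open. Table~\ref{tab} gives the resulting numbers. We do not treat the non-maximal components for Hermitian groups, which contain no positive representations.

\begin{table}[ht]
\begin{tabular}{c|c|c|c}
Adjoint group & $K_0$ & Positive components & All components\\ \hline
$F_{4(4)}$ & $\SO(3)$ & 3 & 5\\
$E_{6(2)}$ & $\PU(3)$ & 3 & 9\\
$E_{7(-5)}$ & $\PSp(3)$ & 2 & 6\\
$E_{8(-24)}$ & $F_4$ & 1 & 3\\ \hline
$E_{7(-25)}$ & $F_4$ & 1 & not treated
\end{tabular}
\medskip
\caption{Number of connected components for a closed surface}\label{tab}
\end{table}

Now let $S$ be a surface without boundary, with at least one puncture and $\chi(S)<0$. As in~\cite{GRW}, let $G$ be any connected semisimple group with finite center and a positive structure. Fix an ideal triangulation, and let $\sigma\colon\Rep_+^{\fr}(\pi_1(S),G)\to\R$ be the shear along one of its edges, defined in~\eqref{eq:sigma}.

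\begin{teo}\label{thm:punctured}
The space $\Rep_+(\pi_1(S),G)$ of positive non-framed representations is homeomorphic to the half $\{\sigma\geq0\}$ of the space~\eqref{eq:GRW}. The representations whose peripheral holonomies are all $\Theta$-loxodromic correspond to $\{\sigma>0\}$, which is homeomorphic to the whole of~\eqref{eq:GRW}. The map forgetting the framing has a continuous section and is a homotopy equivalence. In particular, $\Rep_+(\pi_1(S),G)$ is homotopy equivalent to $K_0^{1-\chi(S)}/K_0$.
\end{teo}

For closed surfaces we follow N.\;Hitchin's method~\cite{H87,H92} and minimize the energy on each component. A criterion for a smooth point to be a local minimum goes back to~\cite{BGG}. It has been exploited one classical group at a time, with a separate study of singular points. We add two ingredients. First, every component contains a minimum satisfying the criterion, even if that minimum is singular (Theorem~\ref{thm:min}). Second, the solutions of the criterion can be classified for all simple Lie algebras at once (Proposition~\ref{prop:lie}).

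\subsection*{Structure of the paper:}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:energy} we study minima of the energy, and in Section~\ref{sec:lie} the nilpotent elements they produce. Theorems~\ref{thm:cayley}, \ref{thm:count} and~\ref{thm:all} are proved in Section~\ref{sec:closed}. Theorem~\ref{thm:punctured} is proved in Section~\ref{sec:punctured}, which only uses Section~\ref{sec:pos}. Section~\ref{sec:examples} contains examples.

\section{Preliminary observations}\label{sec:prelim}

\subsection{Groups with positive structure}\label{sec:pos}
Let $G$ have a $\Theta$-positive structure, where $\Theta$ is a subset of the set $\Delta$ of simple roots. Let $\Pp=\Up\rtimes\Lv$ be the associated parabolic subgroup and $\F=G/\Pp$. We write $\infty\in\F$ for the flag fixed by $\Pp$ and $o$ for the flag fixed by the opposite parabolic subgroup.

The abelianization of $\fu=\Lie(\Up)$ is a sum $\fu^{ab}=\bigoplus_{\beta\in\Theta}\fu_\beta$ of irreducible $\Lv$-modules. We denote by $u\mapsto\bar u$ the natural homomorphism $\Up\to\fu^{ab}$. Each $\fu_\beta$ contains a closed proper convex $\Lv_0$-invariant cone $c_\beta$ with nonempty interior $\mathring c_\beta$. Its dual cone is $c_\beta^*$.

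A tuple of flags is \defin{positive} if some element of $G$ maps it to $(\infty,o,u_1o,u_1u_2o,\dots)$ with all $u_i\in\Upp$. This element is unique up to $\Lv_0$, and positivity is preserved by cyclic permutations and by passing to subtuples~\cite[Section~2.3]{GRW}.

\begin{fact}[\cite{GW,GLW}]\label{fact:semigroup}
Let $\Unn$ be the closure of the open semigroup $\Upp$.
\begin{enumerate}
\item One has $\Unn\,\Upp\,\Unn\subset\Upp$.
\item For some word $\beta_1\dots\beta_l$ containing every element of $\Theta$, the product of exponentials maps $\prod c_{\beta_i}$ onto $\Unn$ and $\prod\mathring c_{\beta_i}$ onto $\Upp$. Hence $\bar u\in\prod_\Theta\mathring c_\beta$ for $u\in\Upp$, and elements $u_n\in\Unn$ tend to the identity as soon as $\bar u_n\to0$.
\item (Nesting property.) For $v\in\Upp$, the sets $\Upp o$ and $v\,\Upp o$ coincide in a neighborhood of $\infty$.
\end{enumerate}
\end{fact}

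We put $\Rep=\Hom/G$. A representation of $\pi_1(\Sigma)$ is \defin{positive} if it admits an equivariant map $\partial_\infty\pi_1(\Sigma)\to\F$ sending cyclically ordered tuples to positive tuples.

\begin{fact}[\cite{GLW,BGLPW}]\label{fact:closed}
Positive representations of $\pi_1(\Sigma)$ are discrete, faithful and reductive, and they form a union of connected components.
\end{fact}

For a simple adjoint split group, the $\Delta$-positive representations form the Hitchin component, and their nontrivial holonomies have regular Jordan projection~\cite{FG}. They are also $\Theta$-positive for any other positive structure on the group~\cite{GW}.

\subsection{Flat connections and Higgs bundles}
From here to the end of Section~\ref{sec:closed}, $G$ is a simple adjoint group and $G_\CC$ is its complexification. Let $K$ be a maximal compact subgroup, with Cartan involution $\theta$ and decomposition $\g=\fk\oplus\fp$. The complexifications are $H=G_\CC^\theta$ and $\gc=\fh\oplus\fm$. The group $G$ is Hermitian when $\fh$ has nonzero center. In that case $\fm=\fm^+\oplus\fm^-$ under the action of this center. We write $B$ for the Killing form, $\bar x$ for conjugation with respect to $\g$, and $x^*=-\theta\bar x$. Then $B(x,y^*)$ is a Hermitian product.

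A \defin{flat pair} consists of a connection $A$ on a principal $K$-bundle over $\Sigma$ and a $\fp$-valued one-form $\Psi$ such that $D=A+\Psi$ is flat. Its \defin{energy} is $\|\Psi\|^2$, and it is \defin{harmonic} if $d_A{\star}\Psi=0$. In this case the $(1,0)$-part $\varphi$ of $\Psi$ is a holomorphic section of $E(\fm)\otimes\K$, where $E$ is the holomorphic $H$-bundle defined by $A$.

\begin{fact}[\cite{H87,Cor,Sim,GGM}]\label{fact:NAH}
A representation is the holonomy of a harmonic pair if and only if it is reductive. Harmonic pairs are those of least energy with given holonomy. The assignment $(A,\Psi)\mapsto(E,\varphi)$ identifies the reductive part of $\Rep(\pi_1(\Sigma),G)$ with the moduli space $\M(G)$ of polystable Higgs bundles, on which the energy is continuous and proper. The Higgs vector bundle $(E(\gc),\ad\varphi)$ is polystable of degree zero.
\end{fact}

\begin{fact}[\cite{Ram,AB,AnB}; see~\cite{Oli} for disconnected groups]\label{fact:compact}
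Let $K'$ be a compact Lie group with semisimple Lie algebra. The topological type is a bijection from $\pi_0(\Hom(\pi_1(\Sigma),K')/K')$ to the set of isomorphism classes of $K'$-bundles, which is $\pi_1(K')$ if $K'$ is connected. A holomorphic $K'_\CC$-bundle comes from a representation into $K'$ if its adjoint vector bundle is polystable.
\end{fact}

\subsection{Magical triples and Cayley components}
Let $(e,h,f)$ be an $\fsl_2$-triple with $h\in\fh$ and $e,f\in\fm$. Let $V_j\subset\gc$ be the space of highest weight vectors of $h$-weight $2j$. Thus $\fc=V_0$ is the centralizer of the triple.

\begin{df}[\cite{BCGGO}]
The triple is \defin{magical} if $\fc\subset\fh$ and $V_j\subset\fm$ for all $j>0$.
\end{df}

A magical triple determines $\theta$, so magical triples that are conjugate under $G_\CC$ are conjugate under $H$. The weights of $h$ are even, so $h/2$ defines a torus $T\cong\CC^*$ in $H$. Let $C\subset H$ be the centralizer of the triple. The Cayley transform of the triple defines a homomorphism $\iota\colon\PSL_2(\R)\to G$.

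\begin{fact}[\cite{BCGGO}]\label{fact:cayley}
\leavevmode
\begin{enumerate}
\item Conjugacy classes of magical triples correspond to the subsets $\Theta$ for which $G$ has a positive structure. There is at most one such subset, except that split groups of types $B$, $C$, $F_4$ have two, one of them being $\Delta$. The centralizer of $\iota$ is $K_0$, and its complexification is $C$. The algebra $\fc$ is semisimple, possibly zero, unless $\g\cong\so(p,p+1)$ with $p\geq2$.
\item There are a real group $\tilde G$ with maximal compact subgroup $K_0$, integers $m$ and $l_i$, and an open and closed embedding
$$\M_{\K^{m+1}}(\tilde G)\times\textstyle\bigoplus_iH^0(\Sigma,\K^{l_i+1})\to\M(G).$$
It sends a point with underlying $C$-bundle $E_C$ to the bundle induced from the $T\times C$-bundle $\K\times E_C$, with Higgs field $f+\sum_{j>0}\phi_j$. The sections $\phi_j\in H^0(E_C(V_j)\otimes\K^{j+1})$ are given by the twisted Higgs field and the differentials. The components of the image are the \defin{Cayley components}. They contain no representation into $K$.
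\item Let $\rho_0$ be the representation uniformizing $\Sigma$ and let $\kappa\in\Hom(\pi_1(\Sigma),K_0)$. Then $(\iota\circ\rho_0)\cdot\kappa$ is $\Theta$-positive. It is the image of the point where $E_C$ is the flat bundle of $\kappa$ and all $\phi_j$ vanish.
\end{enumerate}
\end{fact}

We call the representations in (3) the \defin{model representations} for $\Theta$.

\begin{fact}\label{fact:known}
Theorem~\ref{thm:cayley} holds if $\Theta=\Delta$ \cite{H92,FG}, and if $G$ is Hermitian of tube type and $\F$ is its Shilov boundary \cite{BIW,BGR}. Theorems~\ref{thm:cayley} and~\ref{thm:all} hold for $G=\SO(p,p+1)$ with $p\geq3$ \cite{ABCGGO,BP}.
\end{fact}

\section{Minima of the energy}\label{sec:energy}

If $\psi$ is semisimple with real eigenvalues, an index $k\in\R$ will denote the $k$-eigenspace of $\ad\psi$.

\begin{teo}\label{thm:min}
Every connected component of $\Rep(\pi_1(\Sigma),G)$ contains the holonomy of a harmonic pair with the following property. There is an $A$-parallel section $\psi=\psi^*$ of $E(\fh)$ such that $[\psi,\varphi]=-\varphi$ and
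\begin{equation}\label{eq:iso}
\ad\varphi\colon E(\fh)_k\to E(\fm)_{k-1}\otimes\K\quad\text{is an isomorphism for all }k<0.
\end{equation}
\end{teo}

Fix a component. A flat pair is \defin{minimal} if it has the least energy among all flat pairs with holonomy in this component. Minimal pairs are harmonic.

\subsection{Choice of a minimum}
For a harmonic pair, integration by parts gives
\begin{equation}\label{eq:split}
\langle d_D\eta,d_D\eta'\rangle=\langle d_A\eta,d_A\eta'\rangle+\langle[\Psi,\eta],[\Psi,\eta']\rangle
\end{equation}
for all $\g$-valued sections $\eta,\eta'$. So the Lie algebra $\fz$ of $D$-parallel sections consists of the $A$-parallel sections commuting with $\Psi$. In particular, $\fz=\fz_\fk\oplus\fz_\fp$.

\begin{lem}\label{lem:abelian}
There is a minimal pair for which $\fz$ is abelian.
\end{lem}

\begin{proof}
A flat pair is the same as an equivariant map $\tilde\Sigma\to G/K$. If the holonomy lies in a parabolic subgroup, we can project this map along the orbits of the unipotent radical. This does not increase the energy, and it replaces the holonomy by its Levi part, which is a limit of conjugates. So it suffices to minimize over reductive representations, and minimal pairs exist by Fact~\ref{fact:NAH}. Choose one with $\dim\fz$ as small as possible.

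Let $z\in\fz_\fk$ and let $\alpha$ be a closed real one-form which is not exact. For all $t\in\R$ the pair $(A+t\alpha z,\Psi)$ is flat and minimal. On the eigenbundle where $\ad z=i\mu$, the connection has been tensored by the flat line bundle $d+it\mu\alpha$. Only finitely many characters occur as subrepresentations of the original holonomy. Hence, for $t$ outside a countable set, the eigenbundles with $\mu\neq0$ have no parallel sections. The new algebra $\fz$ is then the centralizer of $z$ in the old one. By our choice, $z$ is central in $\fz$.

Thus $\fz_\fk$ is central. Finally $[\fz_\fp,\fz_\fp]\subset\fz_\fk$ and $B([\fz_\fp,\fz_\fp],\fz_\fk)=B(\fz_\fp,[\fz_\fp,\fz_\fk])=0$, so $[\fz_\fp,\fz_\fp]=0$.
\end{proof}

We keep this pair for the rest of the section.

\subsection{First and second variation}
For $\g$-valued one-forms put $\Omega(u,v)=\int_\Sigma B(u\wedge v)$ and $Jv=\star v^*$. Then $\langle u,v\rangle=\Omega(u,Jv)$, and $J$ is a complex structure preserving $\Omega$. A form $v$ is harmonic when $v$ and $Jv$ are $d_D$-closed. The Hodge decomposition of one-forms is
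$$\im d_D\oplus\{\text{harmonic forms}\}\oplus J(\im d_D).$$
The first summand is $\Omega$-isotropic and $\Omega$-orthogonal to the second, so the third is as well. Since $\fz^*=\fz$, all three summands are preserved by $\ad\fz$.

The next lemma is a case of the quadraticity of representation varieties (compare~\cite{GM}). We include its short proof.

\begin{lem}\label{lem:integrate}
Let $v$ be harmonic with $\Omega([z,v],v)=0$ for all $z\in\fz$. Then there is a path of flat connections $D+v_t$ with $v_t=tv+O(t^2)$.
\end{lem}

\begin{proof}
The operator $d_D$ maps $J(\im d_D)$ isomorphically onto the exact two-forms. By the implicit function theorem and elliptic regularity, there are smooth forms $u_t=O(t^2)$ in $J(\im d_D)$ with the following property: for $v_t=tv+u_t$, the curvature $R_t=d_Dv_t+\frac12[v_t\wedge v_t]$ is orthogonal to the exact two-forms. For $z\in\fz$, the remarks above give
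$$2\int_\Sigma B(z,R_t)=\Omega([z,v_t],v_t)=t^2\,\Omega([z,v],v)=0.$$
By Poincar\'e duality $R_t$ is exact, so it vanishes.
\end{proof}

\begin{lem}\label{lem:psi}
There is an $A$-parallel section $\psi=\psi^*$ of $E(\fh)$ with $[\psi,\varphi]=-\varphi$. It commutes with $\fz$. If $D+v$ is flat, then
\begin{equation}\label{eq:Q}
\|\Psi+v_\fp\|^2-\|\Psi\|^2=Q(v):=\|v_\fp\|^2+\Omega([i\psi,v],v).
\end{equation}
\end{lem}

\begin{proof}
The harmonic part $v_0$ of $\Psi$ commutes with $\fz$, because $\Psi$ does. So Lemma~\ref{lem:integrate} applies to it. The derivative of the energy along the resulting path is $2\langle v_0,\Psi\rangle=2\|v_0\|^2$, and therefore $v_0=0$. The form $J\Psi=\star\Psi$ is closed and has no harmonic part, so $\star\Psi=-d_D\xi$ for some $\xi=\xi_\fk+\xi_\fp$.

By~\eqref{eq:split}, the forms $d_D\xi_\fk$ and $d_D\xi_\fp$ are orthogonal. Since $d_A\Psi=0$,
$$\|d_D\xi_\fp\|^2=-\langle d_A\xi_\fp,\star\Psi\rangle=\Omega(d_A\xi_\fp,\Psi)=0.$$
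So we may take $\xi=\xi_\fk$. Then $d_A\xi=0$ and $[\xi,\Psi]=\star\Psi$. As $\star\varphi=-i\varphi$, the section $\psi=-i\xi$ satisfies the first assertion.

For $z\in\fz$ we have $d_D[\xi,z]=-[\star\Psi,z]=0$, so $[\xi,z]\in\fz$. Moreover $B([\xi,z],z')=B(\xi,[z,z'])=0$ for all $z'\in\fz$. Since $B$ is nondegenerate on $\fz$, we get $[\xi,z]=0$.

Finally, if $d_Dv+\frac12[v\wedge v]=0$, then
$$2\langle v,\Psi\rangle=2\,\Omega(d_D\xi,v)=-2\int_\Sigma B(\xi,d_Dv)=\Omega([\xi,v],v).$$
This gives~\eqref{eq:Q}.
\end{proof}

Let $\mathcal H$ be the space of $d_D$-closed forms $w=a+b$ with $a\in\Omega^{0,1}(E(\fh))$ and $b\in\Omega^{1,0}(E(\fm))$. The $\fm$- and $\fh$-components of the equation $d_Dw=0$ are
$$\bar\partial_Ab+[\varphi\wedge a]=0,\qquad\partial_Aa+[\varphi^*\wedge b]=0.$$
By the K\"ahler identities~\cite{Sim}, $\mathcal H$ is the space of harmonic representatives of the hypercohomology group $\mathbb H^1$ of the complex $\ad\varphi\colon E(\fh)\to E(\fm)\otimes\K$. The Hermitian operator
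$$Nw=[\psi,w]+b$$
preserves $\mathcal H$. Its $k$-eigenspace is $\mathbb H^1(\mathcal C_k)$, where $\mathcal C_k$ is the complex $E(\fh)_k\to E(\fm)_{k-1}\otimes\K$.

For $w\in\mathcal H$ put $v=w+\bar w$. One has $\star w^*=i\bar w$, so $v$ is harmonic, and the Hermitian product on forms $a+b$ is $\langle w',w\rangle=i\,\Omega(w',\bar w)$. Also $\Omega(w',w)=0$ for any two such forms. Hence, for every section $s=s^*$ of $E(\fh)$,
\begin{equation}\label{eq:moment}
\Omega([is,v],v)=2\langle[s,w],w\rangle,\qquad\text{and so}\qquad Q(v)=2\langle Nw,w\rangle.
\end{equation}
For $z\in\fz_\fp$, comparing types gives $\Omega([z,w],\bar w)=0$, and therefore
\begin{equation}\label{eq:momentp}
\Omega([z,v],v)=2\operatorname{Re}\Omega([z,w],w).
\end{equation}

The section $\psi$ can be changed by any element of $i\fz_\fk$. We use this freedom to deal with the singularities. A related convexity argument on the weights of the centralizer is used by I.\;Kim and P.\;Pansu~\cite{KP} to study flexibility.

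\begin{lem}\label{lem:farkas}
After adding an element of $i\fz_\fk$ to $\psi$, one has $\mathbb H^1(\mathcal C_k)=0$ for all $k<0$.
\end{lem}

\begin{proof}
The operators $N$ and $\ad s$, for $s\in i\fz_\fk$, are Hermitian and commute. Choose an orthonormal basis $(w_n)$ of $\mathcal H$ with $Nw_n=k_nw_n$ and $[s,w_n]=\lambda_n(s)w_n$. We need an $s$ with $k_n+\lambda_n(s)\geq0$ for all $n$. If there is none, Farkas' lemma gives numbers $x_n\geq0$ such that
$$\sum x_n\lambda_n=0,\qquad\sum x_nk_n<0.$$
Choose them with minimal support.

No indices $n,n'$ in the support, equal or not, satisfy both $\lambda_n+\lambda_{n'}=0$ and $k_n+k_{n'}=1$. Otherwise we could decrease $x_n$ and $x_{n'}$ by the same amount until one of them vanishes, and both conditions would persist.

Put $w=\sum\sqrt{x_n}\,w_n$ and $v=w+\bar w$. By~\eqref{eq:moment}, $\Omega([z,v],v)=0$ for $z\in\fz_\fk$. Now let $z\in\fz_\fp$; it commutes with $\psi$ and with $\fz_\fk$. The number $\Omega([z,w_n],w_{n'})$ pairs the $\fh$-part of one form with the $\fm$-part of the other. It therefore vanishes unless $\lambda_n+\lambda_{n'}=0$ and $k_n+k_{n'}-1=0$. By~\eqref{eq:momentp}, $\Omega([z,v],v)=0$ in this case too.

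So Lemma~\ref{lem:integrate} applies to $v$. By~\eqref{eq:Q}, the energy changes along the resulting path by $t^2Q(v)+O(t^3)$. But $Q(v)=2\sum x_nk_n<0$, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
It remains to apply the degree argument of~\cite{BGG}. Let $k<0$, $U=E(\fh)_k$ and $V=E(\fm)_{k-1}$. By Lemma~\ref{lem:farkas} and the Riemann--Roch theorem,
$$0\leq\chi(\mathcal C_k)=\deg U-\deg V-(g-1)(\operatorname{rk}U+\operatorname{rk}V).$$
Let $r$ be the generic rank of $\ad\varphi$ on $U$, and let $I\otimes\K\subset V\otimes\K$ be the saturation of its image. The kernel is a Higgs subbundle of $E(\gc)$, and $V/I$ is a Higgs quotient. By semistability, the kernel has degree at most $0$ and $\deg V/I\geq0$. Hence
$$\deg U\leq\deg I+r(2g-2)\leq\deg V+r(2g-2).$$
Together these inequalities force $r=\operatorname{rk}U=\operatorname{rk}V$ and $\deg U=\deg(V\otimes\K)$. So the map is an isomorphism.
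\end{proof}

\section{Nilpotent elements at the minima}\label{sec:lie}

We now classify the solutions of~\eqref{eq:iso} at a point of $\Sigma$.

\begin{prop}\label{prop:lie}
Let $\psi\in\fh$ be semisimple with real eigenvalues, and let $f\in\fm_{-1}$ be nonzero. Assume that $\ad f\colon\fh_k\to\fm_{k-1}$ is bijective for all $k<0$. Complete $f$ to an $\fsl_2$-triple with $h\in\fh_0$ and $e\in\fm_1$. Then one of the following holds:
\begin{enumerate}
\item the triple is magical and $\psi-h/2$ lies in the center of $\fc$;
\item $G$ is Hermitian, $f\in\fm^+\cup\fm^-$, and $\ad h$ has an odd eigenvalue.
\end{enumerate}
\end{prop}

The triple exists by the graded Jacobson--Morozov theorem. The element $\zeta=\psi-h/2$ centralizes it. Together with $\theta$, the compact form of the triple and $i\zeta$ generate a relatively compact group of automorphisms. So in this section we may choose the compact form of $\gc$, still $\theta$-stable, so that $e^*=f$ and $\zeta^*=\zeta$.

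A \defin{string} of type $(j,z,\epsilon)$ is a $\theta$-stable irreducible $\fsl_2$-submodule of $\gc$ of dimension $2j+1$, on which $\zeta$ acts by $z$, and on whose lowest weight vector $\theta$ acts by $\epsilon$. We call $j$ its spin. Its weight vectors lie alternately in $\fh$ and $\fm$, and their $\psi$-weights are $z-j,\dots,z+j$. The algebra $\gc$ is a direct sum of strings.

\begin{lem}\label{lem:strings}
Let $S$ be a string of type $(j,z,\epsilon)$.
\begin{enumerate}
\item If $j$ is an integer and $\epsilon=1$, then $j=z=0$.
\item If $j$ is an integer and $\epsilon=-1$, then $|z|\leq j+1$.
\item If $j$ is not an integer, then $\epsilon z\geq j$.
\end{enumerate}
\end{lem}

\begin{proof}
Injectivity of $\ad f$ gives $z-j\geq0$ when the lowest weight vector is in $\fh$. Surjectivity gives $z+j\geq-1$ when the highest weight vector is in $\fm$. Apply this to $S$ and to the string $S^*$, which has type $(j,-z,(-1)^{2j}\epsilon)$.
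\end{proof}

Let $S$ and $S'$ be strings of types $(j,z,\epsilon)$ and $(j',z',\epsilon')$. By the Clebsch--Gordan formula, the bracket maps the summand of spin $l$ of $S\otimes S'$ to zero or to a string of type
\begin{equation}\label{eq:CG}
\bigl(l,\;z+z',\;(-1)^{j+j'-l}\epsilon\epsilon'\bigr).
\end{equation}

\begin{lem}\label{lem:half}
Every non-integral spin is equal to $1/2$.
\end{lem}

\begin{proof}
Let $S$ be a string of even dimension $n=2j+1\geq4$. Replacing it by $S^*$, we may assume that it has type $(j,z,1)$, so $z\geq3/2$. By~\eqref{eq:CG} and Lemma~\ref{lem:strings}, the bracket vanishes on the following summands:
\begin{itemize}
\item the summand of spin $0$ of $S\otimes S$, whose image would have type $(0,2z,-1)$;
\item the summands of even spin $l>0$ of $S\otimes S^*$, whose images would have type $(l,0,1)$.
\end{itemize}
We show that this contradicts the Jacobi identity.

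Choose an orthonormal basis $(u_a)$ of $S$, an involution $a\mapsto a'$ of the indices, and signs $\delta_a=-\delta_{a'}$ such that $\sum\delta_au_a\otimes u_{a'}$ is $\fsl_2$-invariant. Let $\mu\colon\End(S)\cong S\otimes S^*\to\gc$ be the bracket. It sends the matrix unit $E_{ab}$ to $X_{ab}=[u_a,u_b^*]$, and $X_{ab}^*=X_{ba}$. The Jacobi identity and the invariance of $B$ give
\begin{equation}\label{eq:jacobi}
\langle[u_a,u_b],[u_c,u_d]\rangle=B(X_{ad},X_{bc})-B(X_{ac},X_{bd}).
\end{equation}
Let $M_l$ be the squared Hilbert--Schmidt norm of $\mu$ on the summand of spin $l$, and let $M=\sum_{l\text{ odd}}M_l$. We know that $M_l=0$ for even $l>0$. Moreover $nM_0=|\sum X_{aa}|^2$ is positive, because $B(\zeta,\sum X_{aa})=nz$.

Taking $c=a$ and $d=b$ in~\eqref{eq:jacobi} and summing, we get
$$0\leq\sum_{a,b}|[u_a,u_b]|^2=M_0+M-nM_0.$$
Next, the map $E_{ac}\mapsto\delta_a\delta_cE_{c'a'}$ is the adjunction for the invariant symplectic form of $S$. It acts by $(-1)^l$ on the summand of spin $l$. Taking $b=a'$ and $d=c'$ in~\eqref{eq:jacobi}, we get
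$$0=\Bigl|\sum_a\delta_a[u_a,u_{a'}]\Bigr|^2=-2\sum_{a,c}\delta_a\delta_c\langle X_{ac},X_{c'a'}\rangle=2(M-M_0).$$
Hence $0\leq(2-n)M_0$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
Case 1: all spins are integers. By Lemma~\ref{lem:strings}, $V_j\subset\fm$ for $j>0$. Let $y\in\fc\cap\fm$. For $j>0$ we have $[y,V_j]\subset V_j\cap\fh=0$. So $y$ centralizes the sum $W$ of the strings of positive spin. Since $\gc=\fc\oplus W$ and $[\fc,W]\subset W$, the space $W+[W,W]$ is a nonzero ideal, hence equal to $\gc$. Thus $y=0$ and the triple is magical. By Lemma~\ref{lem:strings}(1), $\zeta$ acts trivially on $\fc$.

Case 2: some spin is $1/2$. Let $\fb^\pm$ be the sum of the strings of spin $1/2$ with $\epsilon=\pm1$, and let $\fb=\fb^+\oplus\fb^-$. By Lemma~\ref{lem:half}, $\fb$ is the odd part of $\gc$ for the parity of $h$-weights. So $\fb+[\fb,\fb]$ is an ideal, hence equal to $\gc$.

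The automorphism $\tau=\theta\exp(\frac{\pi i}2\ad h)$ acts by $\mp i$ on $\fb^\pm$, and by a sign on each string of integral spin. The space $[\fb^+,[\fb^+,\fb^+]]$ has $\tau$-eigenvalue $i$, so it lies in $\fb^-$. But $\zeta$ is positive on $\fb^+$ and negative on $\fb^-$, so this space is zero. The same holds with the signs exchanged. Put
$$\g^{(\pm1)}=\fb^\pm,\qquad\g^{(0)}=[\fb^+,\fb^-],\qquad\g^{(\pm2)}=[\fb^\pm,\fb^\pm].$$
These five spaces are distinguished by $\tau$ and by the sign of $\zeta$, so $\gc$ is their direct sum. Using $\tau$ again, $[\fb^\pm,\g^{(p)}]\subset\g^{(p\pm1)}$ for all $p$. Since $\fb$ generates $\gc$, this is a Lie algebra grading. It is preserved by the triple.

Let $\zeta'\in\gc$ act by $p/2$ on $\g^{(p)}$, and put $\psi'=\zeta'+h/2$. Then $\psi'$ acts by $0$ on $\fb\cap\fh$ and by $\pm1$ on $\fb^\pm\cap\fm$. Hence $\theta=\exp(\pi i\ad\psi')$, and the eigenvalues of $\psi'$ are integers between $-2$ and $2$. An eigenvalue $\pm2$ would occur at an end of a string of spin $1$, and this end would lie in $\fh$. Lemma~\ref{lem:strings}(1) excludes this. So $\fh$ is the centralizer of $\psi'$, the group $G$ is Hermitian, and $[\psi',f]=-f$.
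\end{proof}

\section{Space of positive representations of a closed surface and its components}\label{sec:closed}

\begin{prop}\label{prop:model}
Assume that $\g$ is not $\so(p,p+1)$ with $p\geq2$. Let $Z$ be a connected component of $\Rep(\pi_1(\Sigma),G)$. If $G$ is Hermitian, assume that it is of tube type and that $Z$ is a Cayley component for the Shilov boundary. Then $Z$ contains a representation into $K$, or a model representation for one of the positive structures of $G$.
\end{prop}

\begin{proof}
Take $(E,\varphi,\psi)$ as in Theorem~\ref{thm:min}. Suppose first that $G$ is not Hermitian. If $\varphi$ vanishes at some point, then~\eqref{eq:iso} shows that $\psi$ is central in $\fh$. So $\psi=0$ and $\varphi=0$, and the holonomy lies in $K$. Otherwise, alternative (1) of Proposition~\ref{prop:lie} holds at every point.

Suppose now that $G$ is Hermitian. The magical triple $(e,h,f)$ of the Shilov boundary has $f\in\fm^-$ and $\bigoplus_{j>0}V_j=\fm^+$. By Fact~\ref{fact:cayley}(2), every value of $\varphi$ is conjugate to an element of $f+\fm^+$. So it is nonzero, and if it lies in $\fm^+\cup\fm^-$ it is conjugate to $f$, whose weights are even. Again alternative (1) holds at every point.

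Since $\fc$ has trivial center, $2\psi$ is at every point the semisimple element of a magical triple containing $\varphi$. Fix one of these triples $(e,h,f)$. Let $H_0$ be the centralizer of $h$ in $H$. If $f'\in\fm_{-1}$ belongs to a triple with semisimple element $h$, then $[\fh_0,f']=\fm_{-1}$. So the $H_0$-orbit of $f'$ is Zariski open in $\fm_{-1}$, and $f'$ is $H_0$-conjugate to $f$.

Therefore the frames in which $\psi=h/2$ and $\varphi$ is a multiple of $f$ form a holomorphic reduction of $E$ to $T\times C$. The nowhere vanishing section $\varphi$ identifies the $T$-bundle with $\K$. Let $E_C$ be the $C$-bundle. The subbundle $E_C(\fc)\subset E(\gc)$ has degree zero and is annihilated by $\ad\varphi$, so it is polystable. By Fact~\ref{fact:compact}, $E_C$ comes from a representation into $K_0$. By Fact~\ref{fact:cayley}(3), $(E,\varphi)$ is the Higgs bundle of a model representation.
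\end{proof}

The models for $\Delta$ lie in the Hitchin component. For $F_{4(4)}$ we need to locate this component with respect to the other positive structure.

\begin{lem}\label{lem:F4}
For $G=F_{4(4)}$ and $\Theta\neq\Delta$, the Hitchin component is a Cayley component for $\Theta$.
\end{lem}

\begin{proof}
Here $\Theta=\{\alpha_1,\alpha_2\}$ consists of the long simple roots, $m=3$, and $\tilde G$ is $\SL_3(\R)$ with simple roots $\alpha_3,\alpha_4$~\cite{BCGGO}. Consider the stable $\K^4$-twisted Higgs bundle $\K^4\oplus\mathcal O\oplus\K^{-4}$ whose Higgs field is the shift, together with zero differentials. As a $G_\CC$-Higgs bundle, its image under Fact~\ref{fact:cayley}(2) is induced from $\K$ by the cocharacter $h/2+4(\alpha_3^\vee+\alpha_4^\vee)$, and its Higgs field is a constant vector of weight $-1$.

The simple roots take the values $(1,-7,4,4)$ on this cocharacter. The reflections $s_2,s_1,s_3,s_2,s_3,s_4$, applied in this order, change these values to $(1,1,1,1)$. After conjugation, the Higgs field is thus a combination of negative simple root vectors. No coefficient vanishes, since otherwise a fundamental coweight would destabilize the bundle. So this is the Higgs bundle of the model representation for $\Delta$. The two real representations are conjugate under $G_\CC$ and have trivial centralizer, so they are conjugate under $G$.
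\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
By Fact~\ref{fact:known}, we may assume that $\Theta\neq\Delta$, that $G$ is not Hermitian, and that $\g$ is not $\so(p,p+1)$. Then $\Theta$ is the only positive structure, unless $G=F_{4(4)}$.

The positive locus and the Cayley locus are both unions of components, and neither contains a representation into $K$ (Facts~\ref{fact:closed} and~\ref{fact:cayley}). Both contain all model representations for $\Theta$. If $G=F_{4(4)}$, both contain the Hitchin component, by Section~\ref{sec:pos} and Lemma~\ref{lem:F4}. By Proposition~\ref{prop:model}, each locus is therefore the union of the components that contain no representation into $K$. The parametrization is Fact~\ref{fact:cayley}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
If $\Theta=\Delta$, then $K_0$ is trivial and the Hitchin component is the only positive one. Let $\Theta\neq\Delta$. By Theorem~\ref{thm:cayley} and Proposition~\ref{prop:model}, every positive component contains a model representation $(\iota\circ\rho_0)\cdot\kappa$ for $\Theta$, or is the Hitchin component.

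The topological type of $E_C$ is locally constant on $\M_{\K^{m+1}}(\tilde G)$. So two such models lie in the same component only if the flat $K_0$-bundles have the same type. By Fact~\ref{fact:compact}, this happens exactly when the two representations $\kappa$ lie in the same component.

Finally, the Jordan projections of the holonomies of such a model vanish on $\Delta\smallsetminus\Theta$. So no model for $\Theta$ lies in the Hitchin component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The case $\g=\so(p,p+1)$ is part of Fact~\ref{fact:known}. In the other cases the dichotomy follows from Proposition~\ref{prop:model} and Facts~\ref{fact:closed} and~\ref{fact:cayley}(3). Since $\fk$ is semisimple, Fact~\ref{fact:compact} shows that the representations into $K$ of each topological type form a nonempty connected set of conjugacy classes. Different types lie in different components of $\Rep(\pi_1(\Sigma),G)$. A representation of an infinite group into $K$ cannot be both discrete and faithful.
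\end{proof}

\section{Space of positive non-framed representations of a punctured surface}\label{sec:punctured}

Let $S$ and $G$ be as in Theorem~\ref{thm:punctured}. Let $\tilde P$ be the set of lifted punctures, with its dense cyclic order. A \defin{positive framing} of $\rho$ is a $\rho$-equivariant map $F\colon\tilde P\to\F$ sending cyclically ordered tuples to positive tuples. The representation $\rho$ is \defin{positive} if it has such a framing.

Each $p\in\tilde P$ defines a linear order on $\tilde P\smallsetminus\{p\}$. After acting by $G$, we may assume that
\begin{equation}\label{eq:chart}
F(p)=\infty,\qquad F(q)=u_qo,\qquad u_q^{-1}u_{q'}\in\Upp\ \text{ for }q<q',
\end{equation}
and that $F(q_0)=o$ for a chosen $q_0$. Let $\gamma_p$ be the generator of the stabilizer of $p$ with $\gamma_pq>q$. Then $\rho(\gamma_p)=u\ell$ with $u\in\Upp$ and $\ell\in\Lv_0$.

\subsection{The canonical framing}
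A flag fixed by an element of $G$ is \defin{non-expanding} if the derivative at this flag has no eigenvalue of modulus greater than $1$. The tangent space at $\infty$ is dual to $\fu$. So $\infty$ is non-expanding for $u\ell$ exactly when all eigenvalues of $\ell$ on $\fu^{ab}$ have modulus at least $1$.

\begin{lem}\label{lem:unique}
Let $u\in\Upp$ and $\ell\in\Lv_0$. If $\infty$ is non-expanding for $u\ell$, then it is the only non-expanding fixed flag of $u\ell$.
\end{lem}

\begin{proof}
Let $y\neq\infty$ be another one. By the Bruhat decomposition, $y=ny'$ with $n\in\Up$, where the stabilizer $P'$ of $y'$ meets $\Lv$ in a parabolic subgroup $R$ of $\Lv$ and $\Pp\cap P'=(\Up\cap P')\rtimes R$. Let $W$ be the image of $\fu\cap\Lie(P')$ in $\fu^{ab}$. Since $n^{-1}u\ell n\in P'$, we have
$$\ell\in R,\qquad\bar u+(\ell-1)\bar n\in W.$$
The subspace $W$ is proper, as otherwise $\Up\subset P'$ and $y'=\infty$.

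The subspace $W$ is $R$-invariant, and the center of $\Lv$ separates the summands $\fu_\beta$. So for some $\beta$ the annihilator $W^\perp$ meets $\fu_\beta^*$ in a nonzero $R$-invariant subspace. This subspace contains a highest weight vector for a minimal parabolic subgroup of $R$. In an irreducible representation preserving a proper cone, the highest weight space is a line meeting the cone. Hence the $\ell$-invariant cone $W^\perp\cap c_\beta^*$ is nonzero. By the Perron--Frobenius theorem, it contains $\lambda\neq0$ with $\lambda\circ\ell=r\lambda$ and $r>0$.

Since $\infty$ is non-expanding, $r\geq1$. But $r$ is also an eigenvalue of $n^{-1}u\ell n$ on $\fu^{ab}/W$, which is a subquotient of $T_{y'}\F=\g/\Lie(P')$. So $r=1$. Then $\lambda(\bar u)=\lambda(\bar u+(\ell-1)\bar n)=0$, which is impossible because $\bar u\in\prod\mathring c_\beta$.
\end{proof}

We next take one-sided limits of a framing. Such limits are used in~\cite{BIW,GLW}, and in~\cite{FTWZ} for general Fuchsian groups. Fixed flags of peripheral holonomies are also studied in~\cite{Str,FTWZ}.

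\begin{prop}\label{prop:canonical}
Every positive representation $\rho$ has a unique positive framing $F_\rho$ such that $F_\rho(p)$ is non-expanding for $\rho(\gamma_p)$ for all $p$. It depends continuously on $\rho$.
\end{prop}

\begin{proof}
Let $F$ be a positive framing, normalized as in~\eqref{eq:chart} at some point $r$. As $q$ increases to $p\neq r$, the vector $\bar u_q$ increases for the order given by $\prod c_\beta$ and is bounded by $\bar u_p$. So it converges. By Fact~\ref{fact:semigroup}(2), $u_q$ is Cauchy for a left invariant metric, and has a limit $u_p'$. Put $F'(p)=u_p'o$. This is the left limit of $F$ at $p$. It is therefore independent of $r$, equivariant and left continuous.

If $p<q<q'<p'$, then
$$(u_p')^{-1}u'_{p'}=\bigl((u'_p)^{-1}u_q\bigr)\bigl(u_q^{-1}u_{q'}\bigr)\bigl(u_{q'}^{-1}u'_{p'}\bigr)\in\Unn\,\Upp\,\Unn\subset\Upp.$$
So $F'$ is a positive framing.

Now normalize $F'$ at $p$ and write $\rho(\gamma_p)=u\ell$. Then $F'(\gamma_p^nq_0)=v_no$ with $v_n\in\Upp$ and $\bar v_n=\sum_{k<n}\ell^k\bar u$. By left continuity, $v_no\to\infty$. Suppose that $\ell$ has an eigenvalue of modulus less than $1$ on some $\fu_\beta$. The Perron--Frobenius theorem for $\ell^{-1}$ gives a nonzero $\lambda\in c_\beta^*$ with $\lambda\circ\ell=s\lambda$ and $0<s<1$. Then $\lambda(\bar v_n)$ is bounded. On the other hand, for every $v\in\Upp$, Fact~\ref{fact:semigroup}(3) gives $v_n\in v\,\Upp$ for large $n$, so that $\lambda(\bar v_n)\geq\lambda(\bar v)$. Since $\lambda(\bar v)$ can be arbitrarily large, this is a contradiction. So $F'(p)$ is non-expanding, and we put $F_\rho=F'$.

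Uniqueness follows from Lemma~\ref{lem:unique}. Being a non-expanding fixed flag is a closed condition, so by the same lemma the map $\rho\mapsto F_\rho(p)$ has a closed graph. As $\F$ is compact, this map is continuous.
\end{proof}

\subsection{Shearing}
We use the shearing deformation familiar from hyperbolic geometry and~\cite{FG}. Let $(a_t)$ be the one-parameter subgroup of the center of $\Lv$ which acts by $e^t$ on $\fu^{ab}$. For a transverse pair of flags $(x,y)=b(\infty,o)$ with $b\in G$, put $a_t^{x,y}=ba_tb^{-1}$. Then $a_t^{y,x}=a_{-t}^{x,y}$.

Lift the triangulation to the universal covering and fix a triangle $\tau_0$. For a triangle $\tau$, let $(p_1,q_1),\dots,(p_n,q_n)$ be the edges crossed on the way from $\tau_0$ to $\tau$. We orient them so that $p_i$, $q_i$ and the third vertex of the next triangle are cyclically ordered. Given a positive framed representation $(\rho,F)$, put
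$$b_t(\tau)=a_t^{F(p_1),F(q_1)}\cdots a_t^{F(p_n),F(q_n)},\qquad\rho_t(\gamma)=b_t(\gamma\tau_0)\rho(\gamma),$$
and let $F_t=b_t(\tau)F$ on the vertices of $\tau$. Then $F_t$ is a framing of $\rho_t$. Another choice of $\tau_0$ gives a conjugate pair.

The flags of two adjacent triangles form a quadruple $(\infty,(u')^{-1}o,o,uo)$, where $u,u'\in\Upp$ are defined up to simultaneous conjugation by $\Lv_0$. The deformation replaces $u$ by $a_tua_{-t}$, so the quadruple stays positive. A framing is positive as soon as all these quadruples are~\cite[Section~6]{GRW}. We thus obtain a continuous flow $\Phi_t$ on $\Rep_+^{\fr}(\pi_1(S),G)$.

Fix $\beta\in\Theta$, and for $u\in\Upp$ let
$$\nu(u)=\Bigl(\int_{c_\beta^*}e^{-\lambda(\bar u)}\,d\lambda\Bigr)^{-1/\dim\fu_\beta}.$$
Conjugation by $\Lv_0$ multiplies $\nu$ by a character, which takes the value $e^t$ on $a_t$. For one fixed oriented edge, with $u,u'$ as above, we define
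\begin{equation}\label{eq:sigma}
\sigma=\log\nu(u)-\log\nu(u').
\end{equation}
This function is continuous, and $\sigma\circ\Phi_t=\sigma+t$.

\begin{proof}[Proof of Theorem~\ref{thm:punctured}]
Let $n_p$ be the number of ends of edges at the puncture below $p$. Write $\rho(\gamma_p)=u\ell$ as above, and let $m_p$ be the least modulus of an eigenvalue of $\ell$ on $\fu^{ab}$. Define a continuous function on $\Rep_+^{\fr}(\pi_1(S),G)$ by
$$\varrho=\min_p\frac{\log m_p}{n_p}.$$
If $\tau_0$ has $p$ as a vertex, then $b_t(\gamma_p\tau_0)$ is a product of $n_p$ elements of $\Pp$, each with Levi part $a_t$. So the flow replaces $\ell$ by $a_{n_pt}\ell$, and $\varrho\circ\Phi_t=\varrho+t$.

By Proposition~\ref{prop:canonical}, the map $\rho\mapsto(\rho,F_\rho)$ is a continuous section of the map forgetting the framing, and its image is $\{\varrho\geq0\}$. By Lemma~\ref{lem:unique}, an attracting fixed flag of $\rho(\gamma_p)$ can only be $F_\rho(p)$. Hence all peripheral holonomies are $\Theta$-loxodromic exactly when $\varrho(\rho,F_\rho)>0$.

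The function $\varrho-\sigma$ is invariant under the flow. So $x\mapsto\Phi_{\varrho(x)-\sigma(x)}(x)$ is a homeomorphism, and it carries $\varrho$ to $\sigma$. The flow also identifies the framed space with $\{\sigma=0\}\times\R$, the second coordinate being $\sigma$. Together with~\eqref{eq:GRW}, this proves the first two assertions. It also shows that the image of the section is a strong deformation retract, so the map forgetting the framing is a homotopy equivalence. The homotopy type of the framed space is given in~\cite[Section~7]{GRW}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{$G$ is one of $F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$}
The Lie algebra of $\tilde G$ is respectively $\fsl_3(\R)$, $\fsl_3(\CC)$, $\fsl_3(\mathbb H)$ and $\mathfrak e_{6(-26)}$, and Theorem~\ref{thm:cayley} reads
$$\Rep_+(\pi_1(\Sigma),G)\cong\M_{\K^4}(\tilde G)\times H^0(\Sigma,\K^2)\times H^0(\Sigma,\K^6).$$
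The groups $K_0$, listed in Table~\ref{tab}, are computed in~\cite[Section~9]{GRW}. Their fundamental groups have orders $2,3,2,1$, and the Hitchin component is added for $F_{4(4)}$. In the first three cases, the resulting numbers agree with the numbers of Cayley components found in~\cite{BCGGO}.

The four groups $G$ are connected, with fundamental groups of orders $2,6,4,2$. Theorem~\ref{thm:all} then gives the last column of the table.

\subsection{$G$ is $E_{7(-25)}$}
Here $K_0$ is the compact group $F_4$, which is simply connected. So the space of maximal representations of $\pi_1(\Sigma)$ with positive Toledo invariant is connected. The classical adjoint groups of tube type are treated in~\cite{GO}.

\subsection{Other exceptional groups}
By Theorem~\ref{thm:all}, the character varieties of $\pi_1(\Sigma)$ in $F_{4(-20)}$ and $E_{6(-26)}$ are connected. Those in $G_{2(2)}$, $E_{6(6)}$ and $E_{8(8)}$ have three components: the Hitchin component, and one for each of the two topological types.

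\subsection{Punctured surfaces}
For $G=\mathrm{Sp}_{2n}(\R)$, Theorem~\ref{thm:punctured} shows that the space of maximal non-framed representations of $\pi_1(S)$ is homotopy equivalent to $\mathrm O(n)^{1-\chi(S)}/\mathrm O(n)$. Its number of components was found in~\cite{Str,AGRW}. For $G=E_{8(-24)}$, the homotopy type is that of $F_4^{1-\chi(S)}/F_4$.

\end{document}
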